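\documentclass[a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,stmaryrd}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Qr}{\mathbb{Q}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\APk}{\mathrm{AP}_k}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\DKL}{D_{\mathrm{KL}}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Cov}{Cov}
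\DeclareMathOperator{\logit}{logit}
\DeclareMathOperator{\lcm}{lcm}
\DeclarePairedDelimiter{\br}{\llbracket}{\rrbracket}

\title{The shape of a random set with too many arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Let $X$ count the $k$-term arithmetic progressions in the $p$-biased random
  subset of $\{1,\dotsc,N\}$. We describe this set conditioned on a large
  deviation of $X$. For constant $p$, we show that the logarithmic upper-tail
  probability, divided by $N$, converges to the value of a variational problem
  for finitely many functions of one real variable. Up to $o(N)$ errors, the
  conditioned set is a mixture of inhomogeneous random sets whose density at $x$
  depends only on $x/N$ and on the residue of $x$ modulo a fixed number, all of
  whose prime factors are smaller than $k$. Thus Bohr sets and nilsequences play
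  no role. Congruences do: the modulus is trivial for small deviations, but not
  in general. For vanishing $p$ and $k\ge4$, we show that in the localised regime
  the conditioned set contains almost all of one long progression. Our main tool
  is a Brascamp--Lieb--Luttinger rearrangement inequality for sets of integers.
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $k\ge3$ and let $\APk$ be the family of $k$-term arithmetic
progressions ($k$-APs) in $\br N\coloneqq\{1,\dotsc,N\}$. Form a random set
$\bR\subseteq\br N$ by retaining each number independently with probability $p$,
and let $X$ count the members of $\APk$ that lie in $\bR$. The upper-tail problem
asks two questions. How unlikely is it that $X$ exceeds its mean by a constant
factor? And what does $\bR$ look like when this happens?

For vanishing $p$, the first question has been answered. Following work of
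Chatterjee--Dembo~\cite{CD}, Warnke~\cite{War}, and
Bhattacharya--Ganguly--Shao--Zhao~\cite{BGSZ}, Harel, Mousset, and
Samotij~\cite{HMS22} proved that
\begin{equation}\label{eq:sparse}
  -\log\Pr\big(X\ge(1+\delta)\Ex[X]\big)=(1+o(1))\cdot\sqrt\delta\,Np^{k/2}\log(1/p)
  \qquad\text{if }N^{-1}\log N\ll p^{k/2}\ll1 .
\end{equation}
In~\cite{HMS24}, they went on to treat nearly all deviations and nearly all
vanishing densities. These results exclude the case of constant $p$. They also do
not identify the arithmetic structure of the conditioned set, although
understanding it is the main motivation for such precise estimates
(see~\cite{BG}).

Constant $p$ presents a difficulty that is absent from the sparse problem. Every
strategy that changes the density of a positive proportion of $\br N$ now has a
cost of the same order, $N$. One could raise the density on an interval, on a
residue class, on a Bohr set, or on a level set of a nilsequence, and one could
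combine these at arbitrarily many levels. Each of these changes affects the number
of progressions, so \emph{a priori} the optimal strategy might involve all of
higher-order Fourier analysis. We prove that only the first two kinds of structure
occur.

\subsection{Main results}

Let $J\coloneqq[-1/2,1/2]$ and $L\coloneqq\lcm(1,\dotsc,k-1)$, and set
\[
  I_p(u)\coloneqq u\log\frac up+(1-u)\log\frac{1-u}{1-p}.
\]

\begin{definition}
  A \emph{profile} is a measurable function $F\colon J\times\ZZ\to[0,1]$ that is
  periodic in its second argument; we extend it by zero to $\RR\times\ZZ$. It is
  \emph{regular} if it is continuous on $J\times\ZZ$, takes values in $(p,1)$
  there, has a period that is a power of $L$, and each $F(\cdot,a)$ is even and
  strictly decreasing on $[0,1/2]$. The \emph{discretisation} of $F$ is the
  function $F_{[N]}(x)\coloneqq F(x/N-1/2,x)$ on $\br N$.
\end{definition}

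With $a$ and $b$ uniformly distributed modulo a period of $F$, define
\[
  T(F)\coloneqq(k-1)\cdot\Ex_{a,b}\iint_{\RR^2}\prod_{j=0}^{k-1}F(y+jd,a+jb)\dd y\dd d
  \qquad\text{and}\qquad
  \cI(F)\coloneqq\Ex_a\int_JI_p\big(F(y,a)\big)\dd y .
\]
The normalisation gives $T(1)=1$. For $\tau\in(0,1)$, let
\begin{equation}\label{eq:phi}
  \varphi(\tau)\coloneqq\inf\{\cI(F):F\text{ is a profile and }T(F)\ge\tau\}.
\end{equation}
A profile that attains this infimum is called a \emph{minimiser}. Note that
$\Ex[X]=p^k|\APk|$.

\begin{theorem}\label{thm:main}
  Fix $k\ge3$, $p\in(0,1)$, and $\tau\in(p^k,1)$.
  \begin{enumerate}[(a)]
  \item We have $-\log\Pr\big(X\ge\tau|\APk|\big)=\big(\varphi(\tau)+o(1)\big)\cdot N$.
  \item Minimisers exist. There is a power $Q=Q(k,p,\tau)$ of $L$ such that every
    minimiser agrees almost everywhere with a regular profile of period $Q$.
  \item For each $N$ there is a random regular minimiser $F$ with the following
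    property. Given $F$, let $\bR'$ contain each $x\in\br N$ independently with
    probability $F_{[N]}(x)$. Then $\bR$, conditioned on $X\ge\tau|\APk|$, can be
    coupled with $\bR'$ so that $\Ex|\bR\mathbin\triangle\bR'|=o(N)$.
  \end{enumerate}
\end{theorem}

For example, when $k=3$, the conditional density at $x$ depends only on the
distance of $x$ from $N/2$ and on the last few binary digits of $x$. It is natural
to ask whether the dependence on the residue is real. The answer depends on the
parameters.

\begin{theorem}\label{thm:period}
  Fix $k\ge3$.
  \begin{enumerate}[(a)]
  \item For every $p\in(0,1)$, if $\tau>p^k$ is close enough to $p^k$, then every
    minimiser has period one.
  \item For every $0<\tau\le(40k^2)^{-2}$, if $p$ is small enough, then no
    minimiser has period one.
  \end{enumerate}
\end{theorem}

Hence, for small constant $p$, the conditioned set is equidistributed in residue
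classes when the deviation is small, and loses this symmetry for some larger
deviations. Our next result describes the conditioned set in the range
of~\eqref{eq:sparse}.

\begin{theorem}\label{thm:sparse}
  Fix $k\ge4$ and $\delta>0$, assume that $N^{-1}\log N\ll p^{k/2}\ll1$, and set
  $m\coloneqq\sqrt\delta Np^{k/2}$. Conditioned on $X\ge(1+\delta)\Ex[X]$, with
  probability $1-o(1)$ there is an arithmetic progression $P\subseteq\br N$ with
  $|P|=(1+o(1))m$ and $|P\setminus\bR|=o(m)$.
\end{theorem}

This is a consequence of a stability theorem for sets of integers with almost the
largest possible number of $k$-APs (Theorem~\ref{thm:stability}). That theorem is
false for $k=3$, since the extremal sets found by Green and Sisask~\cite{GS} need
not be close to progressions. We do not determine which of these sets appears in
the conditioned random set.

The main technical result of the paper is a rearrangement inequality. For
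$A_0,\dotsc,A_{k-1}\subseteq\br N$ and $\ell_0,\dotsc,\ell_{k-1}\ge0$, let
\begin{align*}
  \Lambda(A_0,\dotsc,A_{k-1})&\coloneqq N^{-2}\cdot\big|\{(x,d)\in\ZZ^2:x+jd\in A_j\text{ for all }j\}\big|,\\
  V(\ell_0,\dotsc,\ell_{k-1})&\coloneqq\operatorname{area}\{(y,d)\in\RR^2:|y+jd|\le\ell_j/2\text{ for all }j\}.
\end{align*}
Thus $V$ is the continuous count for concentric intervals. Write
$\alpha_j^Q(a)\coloneqq(Q/N)\cdot|A_j\cap(a+Q\ZZ)|$ for the density of $A_j$ in a
residue class. Norms of periodic functions are taken with respect to the uniform
probability measure on a period.

\begin{theorem}\label{thm:rearrangement}
  For all $k\ge3$, $Q\ge1$, and $\eps>0$, the following holds for all large
  enough $N$. If $A_0,\dotsc,A_{k-1}\subseteq\br N$, then
  \[
    \Lambda(A_0,\dotsc,A_{k-1})\le
    \Ex_{a,b}\,V\big(\alpha_0^Q(a),\alpha_1^Q(a+b),\dotsc,\alpha_{k-1}^Q(a+(k-1)b)\big)
    +k\sum_{j=0}^{k-1}\big\|\alpha_j^{LQ}-\alpha_j^Q\big\|_2^2+\eps .
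  \]
\end{theorem}

The case $Q=1$ says that, among sets of given sizes that are equidistributed
modulo $L$, concentric intervals asymptotically maximise $\Lambda$. Some such
assumption is necessary. If $k=3$ and $A_1=\br N$, then taking $A_0=A_2$ to consist
of even numbers gives twice the count that intervals give.

\subsection{The naive mean-field approximation}

For $f\colon\br N\to[0,1]$, extended by zero, we write
\[
  T(f)\coloneqq\frac{k-1}{N^2}\sum_{x,d\in\ZZ}\prod_{j=0}^{k-1}f(x+jd)
  \qquad\text{and}\qquad
  \cI(f)\coloneqq\frac1N\sum_{x\in\br N}I_p\big(f(x)\big),
\]
so that $X/|\APk|=T(\one_\bR)+O(1/N)$. The nonlinear large-deviation estimates
of~\cite{BGSZ,CD} reduce the tail probability to the problem of minimising $\cI(f)$
subject to $T(f)\ge\tau$. This problem has $N$ variables, and the reduction says
nothing about its solutions. As far as we know, for constant $p$ not even the
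convergence of its value had been established. Most of our work goes into showing
that every near-optimal $f$ is close in $L^1$ to the discretisation of a regular
minimiser (Proposition~\ref{prop:stability}).

The reason is as follows. By the arithmetic regularity lemma, $f$ may be modelled
by a function of three variables: a real number, a residue, and a point of a
nilmanifold. Along a random progression, the points of the nilmanifold are
dependent in a complicated way, but they are \emph{pairwise} independent. On the
other hand, an inequality from planar convex geometry shows that $V$ lies below a
tangent quadratic form with no square terms. The expectation of such a form sees
only pairs. Consequently, the structure carried by the nilmanifold can be moved
into the real variable without losing progressions. Residues modulo primes below
$k$ survive because they are not pairwise independent along a progression.

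\subsection{Related works}

For subgraph counts in $G_{n,p}$ with constant $p$, the counterpart of
Theorem~\ref{thm:main}(a) is the theorem of Chatterjee and Varadhan~\cite{CV}.
Lubetzky and Zhao~\cite{LZ} located the symmetry-breaking transition for regular
graphs, and Lim, Im, Kim, Nam, and Yang~\cite{LIKNY} recently described the
optimisers near it. Replica symmetry for progressions in cyclic groups was studied
by Mukherjee and Bhattacharya~\cite{MB}. Our argument needs the real variable and
does not apply to cyclic groups.

The model for Theorem~\ref{thm:rearrangement} is the inequality of Brascamp, Lieb,
and Luttinger~\cite{BLL} on the real line. For three sets, related inequalities
are due to Pollard~\cite{Pol} and to Christ and Iliopoulou~\cite{CI}. For $k$ equal
sets of integers, the optimality of intervals was proved in~\cite{BGSZ}, and their
argument is the starting point of Section~\ref{sec:localised}. Our
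Lemma~\ref{lem:majorant} is close to an inequality of Burago and Ivanov~\cite{BI};
we derive it from the work of B\"or\"oczky, Lutwak, Yang, and Zhang~\cite{BLYZ}.
The idea of revealing a few coordinates to obtain an approximate product measure
is well known (see~\cite{Aus,RT}), and Kozma and Samotij~\cite{KS} used it for lower
tails.

\subsection{Organisation}

Section~\ref{sec:tools} collects the geometric and arithmetic tools, and
Section~\ref{sec:rearrangement} proves Theorem~\ref{thm:rearrangement}. In
Section~\ref{sec:variational}, we analyse the variational problem and prove
Theorem~\ref{thm:main}(b). Section~\ref{sec:dense} completes the proof of
Theorem~\ref{thm:main} and proves Theorem~\ref{thm:period}.
Section~\ref{sec:localised}, which can be read independently, proves
Theorem~\ref{thm:sparse}.

\section{Geometric and arithmetic tools}
\label{sec:tools}

\subsection{Two geometric inequalities}

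The Brascamp--Lieb--Luttinger inequality~\cite{BLL} implies that, for all
measurable $E_0,\dotsc,E_{k-1}\subseteq\RR$ of finite measure,
\begin{equation}\label{eq:BLL}
  \operatorname{area}\{(y,d):y+jd\in E_j\text{ for all }j\}\le V(|E_0|,\dotsc,|E_{k-1}|).
\end{equation}
The planar logarithmic Minkowski inequality~\cite[Theorem~1.4]{BLYZ} states that,
for origin-symmetric convex bodies $K,K'\subseteq\RR^2$ with support functions
$h_K,h_{K'}$,
\begin{equation}\label{eq:logM}
  \frac12\log\frac{\operatorname{area}(K')}{\operatorname{area}(K)}\le\int\log\frac{h_{K'}}{h_K}\dd\bar V_K .
\end{equation}
Here $\bar V_K$ is the cone-volume probability measure. If $K$ is a polygon, then
$\bar V_K$ gives the unit normal of an edge the proportion of $K$ occupied by the
triangle that this edge spans with the origin.

\begin{lemma}\label{lem:majorant}
  For every $\bar\ell\in(0,\infty)^k$, there are $c_{ij}\in[0,1]$ such that
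  $V(\ell)\le\sum_{i<j}c_{ij}\ell_i\ell_j$ for all $\ell\in[0,\infty)^k$, with
  equality at $\ell=\bar\ell$.
\end{lemma}
\begin{proof}
  We may assume that all $\ell_j$ are positive, as otherwise $V(\ell)=0$. Let $K$
  and $K'$ be the polygons that define $V(\bar\ell)$ and $V(\ell)$. Let $v_j$ be the
  total $\bar V_K$-measure of the two normals to the lines
  $y+jd=\pm\bar\ell_j/2$. Then $\sum_jv_j=1$. Moreover $v_j\le1/2$, because two
  opposite edges span a parallelogram inside $K$ whose area is twice that of their
  two triangles. If $v_j>0$, then $h_{K'}/h_K\le\ell_j/\bar\ell_j$ at these
  normals. Hence~\eqref{eq:logM} gives
  \[
    V(\ell)\le V(\bar\ell)\cdot\prod_j(\ell_j/\bar\ell_j)^{2v_j}.
  \]
  The vector $(2v_j)_j$ lies in $[0,1]^k$ and has sum two, so it is a convex
  combination $\sum_{i<j}w_{ij}(e_i+e_j)$ of indicator vectors of pairs. By the
  AM--GM inequality, the product is at most
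  $\sum_{i<j}w_{ij}\ell_i\ell_j/(\bar\ell_i\bar\ell_j)$. Set
  $c_{ij}\coloneqq w_{ij}V(\bar\ell)/(\bar\ell_i\bar\ell_j)$. Keeping only two of the
  constraints shows that $V(\bar\ell)\le\bar\ell_i\bar\ell_j/(j-i)$, so $c_{ij}\le1$.
\end{proof}

\begin{corollary}\label{cor:jensen}
  If $\ell_0,\dotsc,\ell_{k-1}$ are bounded nonnegative random variables, then
  \[
    \Ex\,V(\ell_0,\dotsc,\ell_{k-1})\le V(\Ex\ell_0,\dotsc,\Ex\ell_{k-1})+\sum_{i<j}|\Cov(\ell_i,\ell_j)| .
  \]
\end{corollary}
\begin{proof}
  If some $\Ex\ell_j$ vanishes, then so does the left-hand side. Otherwise, apply
  Lemma~\ref{lem:majorant} with $\bar\ell=\Ex\ell$ and take expectations.
\end{proof}

\subsection{The arithmetic regularity lemma}

We use higher-order Fourier analysis only through the following consequence of the
regularity and counting lemmas of Green and Tao~\cite{GT}. (The corrected version
of the counting lemma assumes a `flag property', which arithmetic progressions
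have.)

\begin{proposition}\label{prop:model}
  For all $Q\ge1$ and $\eps>0$, all large enough $N$, and all
  $A_0,\dotsc,A_{k-1}\subseteq\br N$, there exist a multiple $q$ of $Q$, a
  probability space $(Z,\zeta)$, a probability measure $\nu$ on $Z^k$, and
  measurable functions $\Phi_j\colon\RR\times\ZZ/q\ZZ\times Z\to[0,1]$ that vanish
  unless their first argument is in $[0,1]$, such that:
  \begin{enumerate}[(i)]
  \item every two-dimensional marginal of $\nu$ is $\zeta\times\zeta$;
  \item $\Lambda(A_0,\dotsc,A_{k-1})$ is within $\eps$ of
    $\Ex_{a,b}\int\!\!\iint\prod_j\Phi_j(y+jd,a+jb,z_j)\dd y\dd d\dd\nu(z)$;
  \item for all $j$ and $r$, the density $\alpha_j^Q(r)$ is within $\eps$ of the
    average of $\iint\Phi_j(y,a,z)\dd y\dd\zeta(z)$ over $a\equiv r\pmod Q$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Let $A\coloneqq\bigcup_j(A_j+jN)\subseteq\br{kN}$. Then
  $N^2\Lambda(A_0,\dotsc,A_{k-1})$ is the sum of $\prod_j\one_A(x+jd)$ over the
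  integer points of the convex set
  $K\coloneqq\{(x,d):jN<x+jd\le(j+1)N\text{ for all }j\}$.

  Apply~\cite[Theorem~1.2]{GT} to $\one_A$ with degree $k-2$, a small
  $\eps'>0$, and a rapidly growing function $\mathcal F$. It yields an $M$, bounded
  independently of $N$, and a decomposition
  $\one_A=f_{\mathrm{nil}}+f_{\mathrm{sml}}+f_{\mathrm{unf}}$. Here
  $\|f_{\mathrm{sml}}\|_{L^2}\le\eps'$ and
  $\|f_{\mathrm{unf}}\|_{U^{k-1}}\le1/\mathcal F(M)$, both $f_{\mathrm{nil}}$ and
  $f_{\mathrm{nil}}+f_{\mathrm{sml}}$ take values in $[0,1]$, and
  \[
    f_{\mathrm{nil}}(x)=\Phi\big(x/(kN),\;x\bmod q_0,\;g(x)\Gamma\big).
  \]
  In this formula, $G/\Gamma$ is a filtered nilmanifold and $g$ is an
  $(\mathcal F(M),kN)$-irrational polynomial sequence. The modulus $q_0$, the
  complexity of $G/\Gamma$, and the Lipschitz norm of $\Phi$ are at most $M$. By
  truncation, we may assume that $0\le\Phi\le1$. The generalised von Neumann
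  theorem, in the form that allows a convex range~\cite[Proposition~7.1]{GTprimes},
  shows that replacing $\one_A$ by $f_{\mathrm{nil}}$ changes the above sum by
  $O(\eps'N^2)$. Similarly, it changes the sum over the intersection of an interval
  with a residue class modulo $Q$ by $O(\eps'N)$.

  Now let $(x,d)$ range over the points of a convex set that lie in a given coset
  of $q\ZZ^2$, where $q\coloneqq q_0Q$. By the counting
  lemma~\cite[Theorem~1.11]{GT}, the tuple $(g(x+jd)\Gamma)_j$ is equidistributed
  with respect to the Haar measure $\nu$ of a translate of the Hall--Petresco
  nilmanifold. For Lipschitz test functions, the error in the sum is an arbitrarily
  small multiple of $N^2$ if $\mathcal F$ grows fast enough and $N$ is large. The
  measure $\nu$ depends neither on the convex set nor on the coset. The
  Hall--Petresco group contains $(\gamma^{u+jv})_j$ for all $\gamma\in G$ and
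  $u,v\in\RR$, so it projects onto $G\times G$ in any two coordinates. This gives
  (i), with $Z=G/\Gamma$ and $\zeta$ its Haar measure.

  Finally, let $\Phi_j(y,a,z)\coloneqq\Phi((j+y)/k,a+jN,z)$ for $y\in[0,1]$. Cutting
  $K$ into convex pieces whose diameter is a small multiple of $N/M$, and applying
  the counting lemma to each piece and each coset, we obtain (ii). The same argument
  for a single linear form gives (iii).
\end{proof}

\section{Rearranging sets of integers: Proof of Theorem~\ref{thm:rearrangement}}
\label{sec:rearrangement}

Apply Proposition~\ref{prop:model} with $LQ$ in place of $Q$ and with a small
$\eps'$ in place of $\eps$. Let $a,b$ be uniform in $\ZZ/q\ZZ$, let $z$ have law
$\nu$, and let $u_0,\dotsc,u_{k-1}$ be uniform in $[0,1]$, all independent. Define
the random sets
\[
  E_j\coloneqq\{y:\Phi_j(y,a+jb,z_j)>u_j\}\subseteq[0,1]
\]
and let $\ell_j\coloneqq|E_j|$. The integral in
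Proposition~\ref{prop:model}(ii) is the expected area of the set of $(y,d)$ with
$y+jd\in E_j$ for all $j$. Therefore, by~\eqref{eq:BLL},
\begin{equation}\label{eq:afterBLL}
  \Lambda(A_0,\dotsc,A_{k-1})\le\Ex\,V(\ell_0,\dotsc,\ell_{k-1})+\eps'.
\end{equation}

Let $\gamma_j(r)\coloneqq\iint\Phi_j(y,r,z)\dd y\dd\zeta(z)$. Write $\gamma_j^Q$ and
$\gamma_j^{LQ}$ for its averages over residue classes modulo $Q$ and $LQ$, and set
$\Delta_j\coloneqq\gamma_j^{LQ}-\gamma_j^Q$. Let $\mathcal G$ be the $\sigma$-algebra
generated by the residues of $a$ and $b$ modulo $Q$. Then
$\Ex[\ell_j\mid\mathcal G]=\gamma_j^Q(a+jb)$.

\begin{claim}\label{claim:cov}
  For all $i<j$, we have
  $\Ex\,|\Cov(\ell_i,\ell_j\mid\mathcal G)|\le\|\Delta_i\|_2\|\Delta_j\|_2$.
\end{claim}
\begin{proof}
  Given $a$ and $b$, the variables $\ell_i$ and $\ell_j$ are independent, by
  Proposition~\ref{prop:model}(i). Hence
  \[
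    \Ex[\ell_i\ell_j\mid\mathcal G]=\Ex[\gamma_i(a+ib)\gamma_j(a+jb)\mid\mathcal G].
  \]
  Given $\mathcal G$ and $a+ib$, the residue $a+jb$ is uniform on a class modulo
  $(j-i)Q$. Since $j-i$ divides $L$, this class is a union of classes modulo $LQ$,
  and it depends on $a+ib$ only through its residue modulo $LQ$. We may therefore
  replace first $\gamma_j$ by $\gamma_j^{LQ}$, and then $\gamma_i$ by
  $\gamma_i^{LQ}$, on the right-hand side. It follows that
  \[
    \Cov(\ell_i,\ell_j\mid\mathcal G)=\Ex[\Delta_i(a+ib)\Delta_j(a+jb)\mid\mathcal G].
  \]
  As $a+ib$ and $a+jb$ are each uniformly distributed, the Cauchy--Schwarz
  inequality gives the claim.
\end{proof}

Applying Corollary~\ref{cor:jensen} conditionally on $\mathcal G$ and using
Claim~\ref{claim:cov}, we obtain
\[
  \Ex\,V(\ell_0,\dotsc,\ell_{k-1})\le\Ex_{a,b}\,V\big(\gamma_0^Q(a),\dotsc,\gamma_{k-1}^Q(a+(k-1)b)\big)+k\sum_j\|\Delta_j\|_2^2 .
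\]
By Proposition~\ref{prop:model}(iii), the functions $\gamma_j^{LQ}$ and $\gamma_j^Q$
are uniformly within $\eps'$ of $\alpha_j^{LQ}$ and $\alpha_j^Q$. Since $V$ is
continuous, the theorem follows from~\eqref{eq:afterBLL} when $\eps'$ is small
enough. \qed

\section{The variational problem}
\label{sec:variational}

Throughout this section, $p\in(0,1)$ and $\tau\in(p^k,1)$ are fixed. Norms of
functions on $\br N$ are taken with respect to the uniform probability measure.
Our goal is the following statement.

\begin{proposition}\label{prop:stability}
  Suppose that the functions $f_N\colon\br N\to[0,1]$, defined for infinitely many
  $N$, satisfy
  \[
    \liminf T(f_N)\ge\tau\qquad\text{and}\qquad\limsup\cI(f_N)\le\varphi(\tau).
  \]
  Then there is a regular minimiser $F$ such that $\|f_N-F_{[N]}\|_1\to0$ along a
  subsequence. In particular, $\cI(f_N)\to\varphi(\tau)$ along this subsequence.
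\end{proposition}

We shall first obtain $F$ as a limit of rearrangements of the $f_N$. This limit
need not be periodic, but we show that the Euler--Lagrange equation forces it to
be. We then use the case of equality to prove that the $f_N$ were almost
rearranged to begin with.

\subsection{Preliminaries}

Let $\ZZ_L\coloneqq\varprojlim\ZZ/L^n\ZZ$, with its Haar probability measure. A
\emph{limit profile} is a measurable function $F\colon J\times\ZZ_L\to[0,1]$, again
extended by zero. We define $T$ and $\cI$ as before, with $a$ and $b$ uniform in
$\ZZ_L$. Profiles whose period is a power of $L$ are limit profiles. Both $T$ and
$\cI$ are continuous in $L^1$.

Expanding the product in $T$, and using the convexity of $I_p$, we find that for
$s\in[0,1]$,
\begin{equation}\label{eq:mix}
  T\big((1-s)F+s\big)\ge(1-s^k)\,T(F)+s^k
  \qquad\text{and}\qquad
  \cI\big((1-s)F+s\big)\le\cI(F)+s\log(1/p).
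\end{equation}
Consequently, the nondecreasing function $\varphi$ is continuous. Every limit
profile is an $L^1$-limit of profiles, so $T(F)\ge\tau$ implies
$\cI(F)\ge\varphi(\tau)$ for limit profiles as well. We call $F$ a \emph{limit
minimiser} if $T(F)\ge\tau$ and $\cI(F)=\varphi(\tau)$.

Every minimiser or limit minimiser satisfies
\begin{equation}\label{eq:active}
  F\ge p\text{ almost everywhere}\qquad\text{and}\qquad T(F)=\tau.
\end{equation}
Indeed, otherwise $\max\{F,p\}$, or $(1-s)F+sp$ for small $s>0$, would satisfy the
constraint at a lower cost. In particular, $F$ is neither the constant $p$ nor the
constant $1$.

The gradient of $T$ at $F$ is the function
\[
  DF(y,a)\coloneqq(k-1)\sum_{j=0}^{k-1}\Ex_b\int_\RR\prod_{i\ne j}F\big(y+(i-j)d,a+(i-j)b\big)\dd d
\]
on $J\times\ZZ_L$. For $0<|c|<k$, the map $(d,b)\mapsto(y+cd,a+cb)$ sends the Haar
measure of $\RR\times\ZZ_L$ to its restriction to $\RR\times(a+c\ZZ_L)$. Hence, for
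$[0,1]$-valued $F$ and $G$,
\begin{equation}\label{eq:DLip}
  \|DF-DG\|_\infty\le k^3\|F-G\|_1 .
\end{equation}
Approximating $F$ by continuous functions shows that $DF$ is continuous. If
$F\ge p$ on $J\times\ZZ_L$, then the term $j=0$ gives $DF\ge p^{k-1}$.

We will also need one explicit computation. For $w>0$, let $\beta_w(y)$ be the
measure of the set of $d$ such that $|y+(i-1)d|\le w$ for all
$i\in\{0,2,3,\dotsc,k-1\}$. Only the constraints $i=0$ and $i=k-1$ matter, and
\begin{equation}\label{eq:beta}
  \beta_w(y)=\frac{\min\{2w,\,(k-1)(w-|y|)_+\}}{k-2}.
\end{equation}
Thus $\beta_w$ is even, nonincreasing in $|y|$, and strictly decreasing on
$[\theta w,w]$, where $\theta\coloneqq(k-3)/(k-1)<1$.

\subsection{Regularity of limit minimisers}

Write $\logit u\coloneqq\log(u/(1-u))$. Let $F_n$ denote the average of $F$ over the
cosets of $L^n\ZZ_L$ in the second variable.

\begin{lemma}\label{lem:EL}
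  Let $F$ be a limit minimiser. After a change on a null set, it satisfies
  \begin{equation}\label{eq:EL}
    \logit F=\logit p+\lambda\cdot DF
  \end{equation}
  for some $\lambda>0$. In particular, $F$ is continuous and $p<F<1$. Moreover,
  $\lambda$ is bounded in terms of $k,p,\tau$, and this bound tends to zero as
  $\tau\downarrow p^k$.
\end{lemma}
\begin{proof}
  Suppose that a limit profile $G$ satisfies $\langle DF,G-F\rangle>0$. Then
  $T(F+s(G-F))>\tau$ for small $s>0$, and the convexity of $\cI$ gives
  $\cI(G)\ge\cI(F)$. By mixing $G$ with the constant $1$, we see that the same
  conclusion holds if $\langle DF,G-F\rangle=0$.

  Define $G_\lambda$ by $\logit G_\lambda=\logit p+\lambda DF$. It is the unique
  minimiser of $G\mapsto\cI(G)-\lambda\langle DF,G\rangle$. As $\lambda$ increases
  from $0$ to $\infty$, it increases from $p$ to $1$. By~\eqref{eq:active}, some
  $\lambda>0$ satisfies $\langle DF,G_\lambda-F\rangle=0$. For this $\lambda$ we
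  have $\cI(G_\lambda)\ge\cI(F)$, so $F=G_\lambda$ almost everywhere.

  Finally, $DF\ge p^{k-1}$ and $\cI(F)\le I_p(\tau^{1/k})$, since the constant
  profile $\tau^{1/k}$ satisfies the constraint in~\eqref{eq:phi}. Hence
  $\logit p+\lambda p^{k-1}\le\logit\tau^{1/k}$, which gives the last assertion.
\end{proof}

\begin{lemma}\label{lem:periodic}
  Let $F$ and $\lambda$ be as in Lemma~\ref{lem:EL}. If $n\ge1$ and
  $\lambda k^4\|F-F_{n-1}\|_2<1$, then $F$ has period $L^n$. If $\lambda k^3<1$,
  then $F$ has period one. In particular, $F$ is always periodic.
\end{lemma}
\begin{proof}
  Let $H\coloneqq F-F_n$. The function $DF_n$ has period $L^n$, the inverse of
  $\logit$ is $1$-Lipschitz, and $F_n$ is the best $L^2$-approximation to $F$ with
  period $L^n$. Therefore~\eqref{eq:EL} implies that
  \begin{equation}\label{eq:H}
    \|H\|_2\le\lambda\|DF-DF_n\|_\infty .
  \end{equation}
  For $n=0$, the second assertion now follows from~\eqref{eq:DLip}.

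  Let $n\ge1$. By telescoping, $(DF-DF_n)/(k-1)$ is a sum of $k(k-1)$ integrals.
  Each has one factor of the form $H(y+cd,a+cb)$ with $0<|c|<k$, and its other
  $k-2$ factors are values of $F$ or $F_n$. Replace these other factors by
  $F_{n-1}$, one at a time. Both $F-F_{n-1}$ and $F_n-F_{n-1}$ have $L^2$-norm at
  most $\|F-F_{n-1}\|_2$. By the Cauchy--Schwarz inequality, each replacement thus
  changes the integral by at most $\|H\|_2\|F-F_{n-1}\|_2$.

  The resulting integral is zero. To see this, fix $d$ and the residue of $b$ modulo
  $L^{n-1}$. The factors $F_{n-1}$ are then constant, while $a+cb$ is uniform on a
  coset of $cL^{n-1}\ZZ_L$. Since $c$ divides $L$, this coset is a union of cosets
  of $L^n\ZZ_L$, on each of which $H$ has mean zero. We conclude that
  \[
    \|DF-DF_n\|_\infty\le k^4\|H\|_2\|F-F_{n-1}\|_2 .
  \]
  Together with~\eqref{eq:H}, this forces $H=0$ under the stated condition. The
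  condition holds for large $n$, because $F_n\to F$ in $L^2$.
\end{proof}

\begin{lemma}\label{lem:regular}
  If a limit minimiser is even in $y$ and nonincreasing in $|y|$, then it agrees
  almost everywhere with a regular minimiser.
\end{lemma}
\begin{proof}
  By Lemmas~\ref{lem:EL} and~\ref{lem:periodic}, we may assume that $F$ is
  continuous and has period $Q$, a power of $L$. It remains to prove strict
  monotonicity. Decomposing every factor into level sets expresses $DF(\cdot,a)$ as
  an integral, with nonnegative weights, of functions
  \[
    y\mapsto\big|\{d:|y+(i-j)d|\le w_i\text{ for all }i\ne j\}\big| .
  \]
  Each of them gives the lengths of the sections of a symmetric convex set, and so
  is nonincreasing in $|y|$.

  Suppose that $F(\cdot,a)$ is constant on $[u,w]$, where $0\le u<w\le1/2$ and $w$
  is maximal. By~\eqref{eq:beta}, we can choose $y_1<y_2$ in $(u,w)$ and $\eta>0$
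  with $\beta_w(y_1)>\beta_{w+\eta}(y_2)$. By the maximality of $w$, the levels $h$
  for which $\{F(\cdot,a)>h\}$ has half-length in $[w,w+\eta]$ form a set of
  positive measure. Consider the terms with $j=1$, with $b\equiv0\pmod Q$, and with
  all $k-1$ levels in this set. They have positive total weight, and each lies
  between $\beta_w$ and $\beta_{w+\eta}$. Hence $DF(y_1,a)>DF(y_2,a)$, which
  contradicts~\eqref{eq:EL}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:stability}}

For $h\in(0,1)$, let $A_h\coloneqq\{x\in\br N:f_N(x)>h\}$. The density of $A_h$ in a
given residue class is nonincreasing in $h$. By Helly's selection theorem, we may
pass to a subsequence along which, for all $n$, $a$, and $h$, the density of $A_h$
in $a+L^n\ZZ$ converges to a limit $\alpha_h^{(n)}(a)\in[0,1]$. For fixed $h$, these
limits form a bounded martingale on $\ZZ_L$. It converges almost surely and in
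$L^2$ to $\alpha_h\coloneqq\limsup_n\alpha_h^{(n)}$, which is nonincreasing in $h$.
Define
\[
  F(y,a)\coloneqq\int_0^1\one\{|y|<\alpha_h(a)/2\}\dd h .
\]

\begin{claim}
  The function $F$ agrees almost everywhere with a regular minimiser, and
  $T(f_N)\to T(F)$.
\end{claim}
\begin{proof}
  For each $a$, the set $\{F(\cdot,a)>h\}$ has measure $\alpha_h(a)$ for all but
  countably many $h$. Since $I_p(u)=I_p(0)+\int_0^uI_p'(h)\dd h$ and $I_p'$ is
  integrable, we obtain $\cI(F)=\lim\cI(f_N)\le\varphi(\tau)$.

  Apply Theorem~\ref{thm:rearrangement} with $Q=L^n$. Letting first $N$ and then $n$
  tend to infinity gives
  \[
    \limsup_{N\to\infty}\Lambda(A_{h_0},\dotsc,A_{h_{k-1}})\le\Ex_{a,b}\,V\big(\alpha_{h_0}(a),\dotsc,\alpha_{h_{k-1}}(a+(k-1)b)\big).
  \]
  Integrate over $(h_0,\dotsc,h_{k-1})\in(0,1)^k$. By Fatou's lemma,
  $\limsup T(f_N)\le T(F)$. Thus $F$ is a limit minimiser, and the claim follows
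  from Lemma~\ref{lem:regular} and~\eqref{eq:active}.
\end{proof}

From now on, $F$ denotes the regular version and $Q$ is a power of $L$ that is a
period of $F$. Let $w_h(a)$ be half the length of $\{F(\cdot,a)>h\}$. As $F$ is
regular, $h\mapsto w_h(a)$ is continuous and takes every value in $[0,1/2]$. By
monotonicity in $h$, we have $\alpha_h^{(n)}(a)=2w_h(a)$ for all $h$ and $a$ whenever
$L^n\ge Q$. Write $A_h(a)\coloneqq A_h\cap(a+Q\ZZ)$.

\begin{claim}\label{claim:equality}
  For all residues $a,b$ modulo $Q$ and all $h_0,\dotsc,h_{k-1}\in(0,1)$,
  \[
    \Lambda\big(A_{h_0}(a),\dotsc,A_{h_{k-1}}(a+(k-1)b)\big)\longrightarrow Q^{-2}\,V\big(2w_{h_0}(a),\dotsc,2w_{h_{k-1}}(a+(k-1)b)\big).
  \]
\end{claim}
\begin{proof}
  Each $A_h(a)$ is asymptotically equidistributed among the classes modulo $LQ$
  that lie in $a+Q\ZZ$. Theorem~\ref{thm:rearrangement} therefore shows that the
  limit superior of the left-hand side is at most the right-hand side. When summed
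  over $a,b$ and integrated over the levels, the two sides give $T(f_N)/(k-1)$ and
  $T(F)/(k-1)$. Since $T(f_N)\to T(F)$, the convergence holds in $L^1((0,1)^k)$.
  The left-hand side is monotone in each $h_j$ and the right-hand side is
  continuous, so it also holds pointwise.
\end{proof}

Fix $a$. Call a level $h$ \emph{good} if $A_h(a)$ differs in $o(N)$ elements from the
set of $x\in a+Q\ZZ$ with $|x/N-1/2|\le w_h(a)$. All levels with
$w_h(a)\in\{0,1/2\}$ are good.

Suppose that $h'$ is good, let $w\coloneqq w_{h'}(a)$, and suppose that
$v\coloneqq w_h(a)$ lies in $(\theta w,w)$. Apply Claim~\ref{claim:equality} with
$b=0$, $h_1=h$, and all other levels equal to $h'$. It states that
\[
  \frac QN\sum_{x\in A_h(a)}\beta_w(x/N-1/2)\longrightarrow\int_{-v}^v\beta_w(y)\dd y .
\]
The set $A_h(a)$ has $(2v+o(1))N/Q$ elements. By~\eqref{eq:beta}, the continuous
function $\beta_w(y)-\beta_w(v)$ is positive for $|y|<v$ and negative for $|y|>v$.
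It follows that $h$ is good. Every value in $(0,1/2)$ can be reached from $1/2$ in
finitely many such steps, so all levels are good. Integrating over $h$ and summing
over $a$ gives $\|f_N-F_{[N]}\|_1\to0$. \qed

\subsection{Proof of Theorem~\ref{thm:main}(b)}

We first show that every sequence of profiles $G^{(i)}$ with
$\liminf T(G^{(i)})\ge\tau$ and $\cI(G^{(i)})\to\varphi(\tau)$ has a subsequence that
converges in $L^1$ to a regular minimiser. By approximation, we may assume that
$G^{(i)}$ is continuous; let $q_i$ be a period of it. Choose an increasing sequence
$N_i\ge i^2q_i$ such that $T$ and $\cI$ change by at most $1/i$ when $G^{(i)}$ is
discretised on $\br{N_i}$, and such that $G^{(i)}$ oscillates by at most $1/i$ on
$y$-intervals of length $iq_i/N_i$. Proposition~\ref{prop:stability} supplies a
regular minimiser $F$ with $\|G^{(i)}_{[N_i]}-F_{[N_i]}\|_1\to0$ along a subsequence.
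For large $i$, the profiles $G^{(i)}$ and $F$ have a common period of at most
$iq_i$. Averaging over blocks of this length shows that $\|G^{(i)}-F\|_1\to0$.

Applied to a minimising sequence, this shows that minimisers exist. Applied to a
constant sequence, it shows that every minimiser is almost everywhere equal to a
regular one.

Finally, suppose that no power of $L$ is a period of all regular minimisers. Then
there are regular minimisers $G^{(i)}$ such that $L^i$ is not a period of $G^{(i)}$.
Along a subsequence, they converge in $L^1$, and thus in $L^2$, to a minimiser $F$
of some period $L^n$. Hence
$\|G^{(i)}-G^{(i)}_n\|_2\le\|G^{(i)}-F\|_2\to0$. The multipliers in
Lemma~\ref{lem:EL} are bounded, so Lemma~\ref{lem:periodic} shows that $G^{(i)}$ has
period $L^{n+1}$ for large $i$. This is a contradiction. \qed

\section{The dense regime}
\label{sec:dense}

For $f\colon\br N\to[0,1]$, let $\Pr_f$ be the law of the random set that contains
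each $x$ independently with probability $f(x)$. Let $\mathcal U$ be the event
$\{X\ge\tau|\APk|\}$.

\subsection{Proof of the lower bound in the dense regime}

Let $F$ be a regular minimiser and let $G\coloneqq(1-s)F+s$ for a small $s>0$.
By~\eqref{eq:mix}, we have $T(G)>\tau$. Under $\Qr\coloneqq\Pr_{G_{[N]}}$, the mean of
$X/|\APk|$ tends to $T(G)$ and its variance is $O(1/N)$, so $\Qr(\mathcal U)\to1$.
The standard tilting argument (see, for example,
\cite[Proposition~2.4]{HMS24}) now gives
\[
  -\log\Pr(\mathcal U)\le(1+o(1))\,\DKL(\Qr\,\|\,\Pr)=\big(\cI(G)+o(1)\big)N .
\]
Letting $s\to0$ and using~\eqref{eq:mix} once more, we conclude that
\begin{equation}\label{eq:lower}
  -\log\Pr(\mathcal U)\le\big(\varphi(\tau)+o(1)\big)N .
\end{equation}

\subsection{Proof of the upper bound and construction of the coupling}

In this subsection, $\bR$ has the conditioned law
$\Qr\coloneqq\Pr(\,\cdot\mid\mathcal U)$, for which
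$\DKL(\Qr\,\|\,\Pr)=-\log\Pr(\mathcal U)$. Let $S$ be an independent $\eta$-biased
random subset of $\br N$, where $\eta\coloneqq1/\log N$. Write
$\omega\coloneqq(S,\bR\cap S)$, let $\Qr_\omega$ be the law of $\bR$ given $\omega$,
and let $f_\omega(x)\coloneqq\Qr_\omega(x\in\bR)$.

The mutual information between $\bR$ and $\omega$ is at most $\Ex|S|\log2=o(N)$.
Hence $\Ex\,\DKL(\Qr_\omega\,\|\,\Pr)\le\DKL(\Qr\,\|\,\Pr)+o(N)$. Since $\Pr$ is a
product measure, this can be rewritten as
\begin{equation}\label{eq:budget}
  N\cdot\Ex\,\cI(f_\omega)+\Ex\,\DKL(\Qr_\omega\,\|\,\Pr_{f_\omega})\le-\log\Pr(\mathcal U)+o(N).
\end{equation}

\begin{claim}\label{claim:pin}
  With probability $1-o(1)$, we have $T(f_\omega)\ge\tau-o(1)$.
\end{claim}
\begin{proof}
  Embed $\br N$ in a cyclic group of prime order between $2kN$ and $4kN$, and let
  $\|\cdot\|$ be the Gowers $U^{k-1}$-norm on this group. Set
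  $g\coloneqq\one_\bR-\one_{\bR\cap S}/\eta$. Given $\bR$, the values of $g$ are
  independent, have mean zero, and are bounded by $1/\eta$. Only cubes with a
  repeated vertex contribute to $\Ex\|g\|^{2^{k-1}}$, which is therefore
  $O(\eta^{-2^{k-1}}/N)=o(1)$. Since $\one_{\bR\cap S}$ is determined by $\omega$, we
  have $\one_\bR-f_\omega=g-\Ex[g\mid\omega]$. By the convexity of the norm,
  $\Ex\|\one_\bR-f_\omega\|\le2\,\Ex\|g\|=o(1)$. The generalised von Neumann theorem
  now gives $\Ex|T(\one_\bR)-T(f_\omega)|=o(1)$. This proves the claim, as
  $T(\one_\bR)\ge\tau-O(1/N)$ on $\mathcal U$.
\end{proof}

By Claim~\ref{claim:pin} and the last assertion of
Proposition~\ref{prop:stability}, with probability $1-o(1)$ we have
$\cI(f_\omega)\ge\varphi(\tau)-o(1)$. Substituting this into~\eqref{eq:budget} gives
the bound matching~\eqref{eq:lower}, which proves Theorem~\ref{thm:main}(a).

Comparing~\eqref{eq:lower} and~\eqref{eq:budget} also shows that
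$\cI(f_\omega)\to\varphi(\tau)$ in probability and that
$\Ex\,\DKL(\Qr_\omega\,\|\,\Pr_{f_\omega})=o(N)$. By the first of these facts and
Proposition~\ref{prop:stability}, we can choose a regular minimiser $F=F^\omega$ for
each $\omega$ so that $\Ex\|f_\omega-F_{[N]}\|_1=o(1)$. By Marton's
inequality~\cite{Mar}, the measure $\Qr_\omega$ can be coupled with the product
measure $\Pr_{f_\omega}$ with expected Hamming distance at most
$\big(N\DKL(\Qr_\omega\,\|\,\Pr_{f_\omega})/2\big)^{1/2}$. The measures
$\Pr_{f_\omega}$ and $\Pr_{F_{[N]}}$ can be coupled with expected distance
$N\|f_\omega-F_{[N]}\|_1$. Composing the two couplings and averaging over $\omega$
proves Theorem~\ref{thm:main}(c). \qed

\subsection{The period: Proof of Theorem~\ref{thm:period}}

Part (a) is immediate from Lemmas~\ref{lem:EL} and~\ref{lem:periodic}. For part (b),
let $m\coloneqq\sqrt\tau$. Suppose that, along a sequence $p\to0$, there is a regular
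minimiser $F=F(y)$ of period one. We will show that $F$ is concentrated on a short
interval, and that it is better to spread this peak over the even numbers of an
interval twice as long.

\begin{claim}
  Along a subsequence, $F$ converges in $L^1$ to the indicator $F_0$ of
  $[-m/2,m/2]$. Moreover, $F(y)\le p+p^{k-1-o(1)}$ for all $|y|\ge r\coloneqq5km$.
\end{claim}
\begin{proof}
  Since $T(F_0)=m^2=\tau$, we have $\varphi(\tau)\le m\log(1/p)$. As
  $I_p(u)\ge u\log(1/p)-\log2$, it follows that $\int F\le m+o(1)$. By Helly's
  theorem, a subsequence converges pointwise to an even function $\tilde F$,
  nonincreasing in $|y|$, with $\int\tilde F\le m$ and $T(\tilde F)\ge m^2$.
  Discarding all factors but the first and the last gives
  $T(\tilde F)\le(\int\tilde F)^2$. Equality forces $\tilde F=1$ almost everywhere
  on its support, so $\tilde F=F_0$ almost everywhere.

  By~\eqref{eq:DLip}, $DF\to DF_0$ uniformly. At the point $y=m/2+m/(2k)$, we have
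  $DF_0(y)>0$ and $F(y)\to0$, so~\eqref{eq:EL} gives $\lambda=O(\log(1/p))$.
  Equation~\eqref{eq:EL} also implies that $F\le pe^{\lambda DF}$. For
  $|y|\ge2m$ we have $DF_0(y)=0$, and hence $F(y)\le p^{1-o(1)}$. If $|y|\ge r$,
  then a $k$-AP through $y$ has at most one term in $[-2m,2m]$. Therefore
  $DF(y)\le p^{k-2-o(1)}$, and the claimed bound follows from
  $F\le pe^{\lambda DF}$.
\end{proof}

Let $g\coloneqq(F-F(r))_+$, which is supported on $[-r,r]$, and define the profiles
\[
  G_1(y,a)\coloneqq p+g(y)
  \qquad\text{and}\qquad
  G_2(y,a)\coloneqq p+g(y/2)\cdot\one\{a\text{ is even}\}.
\]
Then $\cI(G_2)=\cI(G_1)\le\cI(F)$ and, by the claim,
$T(G_1)\ge\tau-p^{k-1-o(1)}$.

Expand $T(G_1)$ and $T(G_2)$ according to the set $E\subseteq\{0,\dotsc,k-1\}$ of
positions at which the summand containing $g$ is chosen. The terms with
$E=\varnothing$ agree, and those with $|E|=1$ are $O(p^{k-1})$. Suppose that
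$|E|\ge2$. A progression with two terms in $[-2r,2r]$ lies in $J$, since
$4kr\le1/2$ by our assumption on $\tau$. After rescaling, the term for $G_2$ thus
equals the term for $G_1$ multiplied by four times the probability that $a+jb$ is
even for all $j\in E$. This factor is $2$ if all elements of $E$ have the same
parity, and is $1$ otherwise.

If $E$ is the set of all even positions, then $|E|\ge2$ and the term for $G_1$ is
$(c+o(1))p^{\lfloor k/2\rfloor}$ for some $c>0$, because $g\to F_0$. As
$\lfloor k/2\rfloor<k-1$, we obtain
\[
  T(G_2)\ge\tau+(c+o(1))p^{\lfloor k/2\rfloor}-p^{k-1-o(1)}>\tau
\]
for small $p$. Hence $G_2$ is a minimiser that violates~\eqref{eq:active}, a
contradiction. \qed

\section{The localised regime}
\label{sec:localised}

A set of $m$ integers contains at most $(1+o(1))m^2/(2(k-1))$ progressions of
length $k$~\cite[Theorem~2.4]{BGSZ}. We prove the corresponding stability
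statement.

\begin{theorem}\label{thm:stability}
  Fix $k\ge4$. If $A\subseteq\ZZ$ has $m\to\infty$ elements and contains
  $(1-o(1))m^2/(2(k-1))$ progressions of length $k$, then
  $|A\mathbin\triangle P|=o(m)$ for some arithmetic progression $P$.
\end{theorem}

\begin{proof}[Derivation of Theorem~\ref{thm:sparse} from Theorem~\ref{thm:stability}]
  Write $\mu\coloneqq\Ex[X]$, so that $\delta\mu=(1+o(1))m^2/(2(k-1))$. The
  hypotheses of~\cite[Theorem~3.1]{HMS22} are verified for $X$, in the range
  of~\eqref{eq:sparse}, in~\cite[Section~4]{HMS22}. The structural conclusion of
  that theorem is the following. Conditioned on $X\ge(1+\delta)\mu$, with
  probability $1-o(1)$ the set $\bR$ contains a set $U$ with $|U|\le(1+o(1))m$ and
  $\Ex[X\mid U\subseteq\bR]\ge(1+\delta-o(1))\mu$.

  The progressions that meet $U$ but are not contained in it contribute
  $O(p|U|^2+Np^{k-1}|U|)=o(\mu)$ to this conditional expectation. Thus $U$ itself
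  contains $(1-o(1))m^2/(2(k-1))$ progressions. This forces $|U|=(1+o(1))m$, and
  Theorem~\ref{thm:stability} applies to $U$. Intersecting the resulting
  progression with $\br N$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
  After deleting fewer than $k$ elements, split $A$ into consecutive blocks
  $B_1<\dotsb<B_{k-1}$ of $n$ elements each. Given a progression
  $x_1<\dotsb<x_k$ in $A$, let $i$ be the least index with
  $x_{i+1}\in B_1\cup\dotsb\cup B_i$. Then both $x_i$ and $x_{i+1}$ lie in $B_i$. So
  $A$ contains at most $(k-1)\binom n2$ progressions. By our assumption, for each
  $i$, all but $o(n^2)$ pairs in $B_i$ are the $i$-th and $(i+1)$-th terms of a
  progression in $A$.

  Let $B\coloneqq B_2$. Since $k\ge4$, almost all pairs in $B$ extend in both
  directions. Hence all but $o(n)$ elements $x\in B$ are \emph{typical}, in the
  sense that $2x-y\in A$ for all but $o(n)$ elements $y\in B$, with a uniform error
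  term. Let $\rho(z)\coloneqq|B\cap(-\infty,z]|$ and $e(x)\coloneqq|\rho(x)-n/2|$.

  \begin{claim}\label{claim:reflect}
    Let $x$ be typical. Apart from $o(n)$ exceptions, every $y\in B$ with
    $|\rho(y)-\rho(x)|\le n/2-e(x)$ satisfies $2x-y\in B$ and
    $\rho(2x-y)=2\rho(x)-\rho(y)+o(n)$.
  \end{claim}
  \begin{proof}
    Let $W$ be the intersection of $B$ with the longest interval centred at $x$
    that lies in $[\min B,\max B]$. The reflection in $x$ maps all but $o(n)$
    elements of $W$ into $W$ and reverses their order. This gives the assertion for
    $y\in W$. The set $W$ contains all of $B$ on one side of $x$, so it contains at
    least $n/2-e(x)-o(n)$ elements on each side.
  \end{proof}

  Fix a small $\eps>0$. For $s<n$, define the set of almost-periods
  \[
    P_s\coloneqq\{t\in\ZZ:|B\setminus(B+t)|\le s\}.
  \]
  These sets are symmetric and satisfy $P_s+P_{s'}\subseteq P_{s+s'}$. For
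  $2^{-100}\eps n\le s\le\eps n$, let $C_s$ be the set of typical $x$ with
  $e(x)\le s/5$. Given $x,x'\in C_s$, put $t\coloneqq2(x-x')$ and
  $\sigma\coloneqq2(\rho(x)-\rho(x'))$. Translation by $t$ is the composition of the
  reflections in $x'$ and $x$. By Claim~\ref{claim:reflect}, it maps all but
  $4s/5+o(n)$ elements of $B$ into $B$, so $t\in P_s$. More precisely,
  \begin{equation}\label{eq:shift}
    y+t\in B\quad\text{and}\quad\rho(y+t)=\rho(y)+\sigma+o(n)
    \quad\text{for all but $o(n)$ elements $y\in B$ with $s\le\rho(y)\le n-s$.}
  \end{equation}

  \begin{claim}\label{claim:periods}
    For some $s\in[2^{-100}\eps n,\eps n]$, there are positive integers $g$ and $M$
    such that
    \[
      P_s\subseteq\{gj:|j|\le M\}\subseteq P_{2s}.
    \]
  \end{claim}
  \begin{proof}
    For every $s$ in this range, $|P_s|\ge|C_s|\ge s/3$. On the other hand,
    $|P_{n/2}|\le2n$, because $\sum_t|B\cap(B+t)|=n^2$. The $j$-fold sumset of $P_s$
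    has at least $j(|P_s|-1)$ elements, and it lies in $P_{n/2}$ for
    $j=\lfloor n/(2s)\rfloor$. Hence $|P_s|\le9s$. Since $1.05^{100}>27$, one of the
    scales $s=2^{-i}\eps n$ with $1\le i\le100$ satisfies
    $|P_s+P_s|\le|P_{2s}|\le2.1|P_s|$.

    Freiman's theorem~\cite{Fre} states that a finite set $P\subseteq\ZZ$ with
    $|P+P|\le3|P|-4$ lies in a progression of length $|P+P|-|P|+1$. As $P_s$ is
    symmetric and contains $0$, it therefore occupies at least nine tenths of some
    set $\{gj:|j|\le M\}$. By the pigeonhole principle, every element of this set
    lies in $P_s+P_s$.
  \end{proof}

  Fix $s$, $g$, and $M$ as in the claim, and choose $x,x'\in C_s$ with
  $\sigma=s/5+o(n)$. Then $t$ is a positive multiple of $g$ and $t\le gM$. By
  monotonicity, \eqref{eq:shift} and its analogue for $-t$ imply that
  $\rho(z\pm t)=\rho(z)\pm\sigma+o(n)$ for every integer $z$ with
  $2s\le\rho(z)\le n-2s$. Let $z_0$ be a median of $B$ and set
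  $Z\coloneqq B\cap[z_0,z_0+t)$, so that $|Z|=\sigma+o(n)$. Applying~\eqref{eq:shift}
  a bounded number of times shows that $B$ differs in $O(s)$ elements from
  \[
    B'\coloneqq Z+\{-rt,\dotsc,-t,0,t,\dotsc,rt\},
    \qquad\text{where }r=n/(2\sigma)-O(1)=\Omega(1/\eps).
  \]
  Here and below, the implied constants are absolute.

  Let $\bar Z$ be the image of $Z$ in $\ZZ/t\ZZ$. For $0\le gj<t$, we have
  $gj\in P_{2s}$, and thus
  \[
    (2r+1)\cdot|\bar Z\setminus(\bar Z+gj)|\le|B'\setminus(B'+gj)|=O(s).
  \]
  Averaging over $j$ shows that $\bar Z$ can be made into a union of classes modulo
  $g$ by $O(\eps s)$ changes: fill every class in which it has density above $1/2$,
  and empty the others. Moreover, all but $o(n)$ elements of $Z$ lie in $C_s$, and
  $2(x-x')\in g\ZZ$ for all $x,x'\in C_s$. So only one class modulo $g$, or two
  classes that differ by $g/2$, need be used. In either case, their union is a
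  single residue class. Hence $B'$, and therefore $B$, differs from an arithmetic
  progression in $O(\eps n)$ elements. As $\eps$ was arbitrary, this difference is
  in fact $o(n)$.

  After an affine change of variable, we may assume that
  $|B\mathbin\triangle\br n|=o(n)$. Then, for all but $o(n^2)$ pairs $x<y$ in
  $\br n$, both $2x-y$ and $y+(k-3)(y-x)$ belong to $A$. For fixed $\eta>0$, every
  integer in $[-(1-\eta)n,0]$ has $\Omega_\eta(n)$ representations of the first
  kind, and every integer in $(n,(k-2-\eta)n]$ has $\Omega_{k,\eta}(n)$
  representations of the second kind. Consequently, $A$ contains all but $o(n)$ of
  the $(k-1)n$ integers in $(-n,(k-2)n]$. Since $|A|=(k-1)n$, this completes the
  proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aus} T.~Austin, \emph{Multi-variate correlation and mixtures of product measures}, Kybernetika 56 (2020).

\bibitem{BGSZ} B.~B. Bhattacharya, S.~Ganguly, X.~Shao, and Y.~Zhao, \emph{Upper tail large deviations for arithmetic progressions in a random set}, Int. Math. Res. Not. IMRN (2020).

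\bibitem{BLYZ} K.~J. B\"or\"oczky, E.~Lutwak, D.~Yang, and G.~Zhang, \emph{The log-Brunn--Minkowski inequality}, Adv. Math. 231 (2012).

\bibitem{BLL} H.~J. Brascamp, E.~H. Lieb, and J.~M. Luttinger, \emph{A general rearrangement inequality for multiple integrals}, J. Funct. Anal. 17 (1974).

\bibitem{BG} J.~Bri\"et and S.~Gopi, \emph{Gaussian width bounds with applications to arithmetic progressions in random settings}, Int. Math. Res. Not. IMRN (2020).

\bibitem{BI} D.~Burago and S.~Ivanov, \emph{Minimality of planes in normed spaces}, Geom. Funct. Anal. 22 (2012).

\bibitem{CD} S.~Chatterjee and A.~Dembo, \emph{Nonlinear large deviations}, Adv. Math. 299 (2016).

\bibitem{CV} S.~Chatterjee and S.~R.~S. Varadhan, \emph{The large deviation principle for the Erd\H{o}s--R\'enyi random graph}, European J. Combin. 32 (2011).

\bibitem{CI} M.~Christ and M.~Iliopoulou, \emph{Inequalities of Riesz--Sobolev type for compact connected Abelian groups}, Amer. J. Math. 144 (2022).

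\bibitem{Fre} G.~A. Freiman, \emph{Foundations of a structural theory of set addition}, American Mathematical Society, 1973.

\bibitem{GS} B.~Green and O.~Sisask, \emph{On the maximal number of 3-term arithmetic progressions in subsets of $\ZZ/p\ZZ$}, Bull. Lond. Math. Soc. 40 (2008).

\bibitem{GT} B.~Green and T.~Tao, \emph{An arithmetic regularity lemma, an associated counting lemma, and applications}, in: An irregular mind, Bolyai Soc. Math. Stud. 21 (2010); corrected version, arXiv:1002.2028.

\bibitem{GTprimes} B.~Green and T.~Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).

\bibitem{HMS22} M.~Harel, F.~Mousset, and W.~Samotij, \emph{Upper tails via high moments and entropic stability}, Duke Math. J. 171 (2022).

\bibitem{HMS24} M.~Harel, F.~Mousset, and W.~Samotij, \emph{Upper tails for arithmetic progressions revisited}, arXiv preprint (2024).

\bibitem{KS} G.~Kozma and W.~Samotij, \emph{Lower tails via relative entropy}, Ann. Probab. 51 (2023).

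\bibitem{LIKNY} S.~Lim, S.~Im, T.~Kim, K.~Nam, and H.~Yang, \emph{Bipodal optimizers in the upper-tail variational problem for regular subgraph densities}, arXiv:2609.15222.

\bibitem{LZ} E.~Lubetzky and Y.~Zhao, \emph{On replica symmetry of large deviations in random graphs}, Random Structures Algorithms 47 (2015).

\bibitem{Mar} K.~Marton, \emph{A simple proof of the blowing-up lemma}, IEEE Trans. Inform. Theory 32 (1986).

\bibitem{MB} S.~Mukherjee and B.~B. Bhattacharya, \emph{Replica symmetry in upper tails of mean-field hypergraphs}, Adv. in Appl. Math. 119 (2020).

\bibitem{Pol} J.~M. Pollard, \emph{A generalisation of the theorem of Cauchy and Davenport}, J. London Math. Soc. 8 (1974).

\bibitem{RT} P.~Raghavendra and N.~Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. SODA (2012).

\bibitem{War} L.~Warnke, \emph{Upper tails for arithmetic progressions in random subsets}, Israel J. Math. 221 (2017).

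\end{thebibliography}

\end{document}
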